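# The space of Zoll magnetic systems on a closed surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a twistor correspondence for all Zoll magnetic systems on a closed oriented surface. We deduce that these systems form a Fréchet manifold, and that every infinitesimal Zoll deformation of every Zoll system is integrable. This includes the local completeness that Bohr and Paternain expected near constant curvature. We also show that every Riemannian metric is a smooth limit of metrics that carry a Zoll magnetic field.

## 1. Introduction

Let $M$ be a closed connected oriented surface. All objects are smooth, and all spaces carry the $C^\infty$ topology.

A *magnetic system* $m=(g,\lambda)$ is a Riemannian metric together with a function on $M$. Its flow, on the unit circle bundle $\pi:N\to M$, consists of the unit speed curves of geodesic curvature $\lambda$. The generator $F$ spans the kernel of
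$$\Omega=\pi^*B-d\alpha,\qquad B=\lambda\,dA_g,$$
where $\alpha$ is the Liouville form.

The system is *Zoll* if its orbits are those of a smooth free circle action. We then have an orbit fibration $p:N\to P$, and $\Omega=p^*\omega_P$ for an area form $\omega_P$. Let $\mathcal Z$ be the set of Zoll systems. The *trivial* ones have constant curvature $K$ and constant $\lambda$, with $K+\lambda^2>0$.

### Known results

- Guillemin [Gu] integrated the infinitesimal Zoll deformations of the round metric on $S^2$. LeBrun and Mason [LM1, LM2] described Zoll metrics on $S^2$ by holomorphic discs. These results have $\lambda=0$.
- Asselle and Benedetti [AB1], and Asselle, Benedetti and Berti [ABB], constructed non-trivial Zoll systems with a circle symmetry on flat and nearly flat tori.
- The best result for general $M$ is due to Bohr and Paternain [BP, Theorem A]. Near each *trivial* system, they associate a Zoll system to every small closed 1-form and small real number. They show that it is non-trivial outside a finite-dimensional set of parameters. They expect, but leave open, that all nearby Zoll systems in the conformal class arise in this way.

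### New results

Let $\mathcal J$ be the Fréchet manifold of complex structures on $M$ that induce its orientation.

A variation $\dot m=(\dot g,\dot\lambda)$ of $m\in\mathcal Z$ is an *infinitesimal Zoll deformation* if the fibre integral $p_*\dot\Omega\in\Omega^1(P)$ vanishes. Equivalently, $\dot\Omega$ integrates to zero over every cylinder swept out by closed orbits. This is the linearised Zoll condition. Let $T_m$ be the space of these variations.

**Theorem A.** *Let $m\in\mathcal Z$ be any Zoll system. Its orbit surface $P$ is diffeomorphic to $M$. There are an open set*
$$\mathcal U\subset\mathcal J\times \big(C^\infty(P)/\mathbb R\big)\times\mathbb R^2,$$
*a point $\tau_0\in\mathcal U$, and a smooth map $\Psi$ from $\mathcal U$ to the space of magnetic systems, with $\Psi(\tau_0)=m$, such that:*

1. *$\Psi$ is a homeomorphism onto an open subset of $\mathcal Z$, and $\Psi(j,\cdot)$ has conformal class $j$;*
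2. *$d\Psi_{\tau_0}$ is a bijection onto $T_m$.*

*These charts make $\mathcal Z$ a Fréchet manifold. Every infinitesimal Zoll deformation is tangent to a smooth curve of Zoll systems.*

This improves [BP, Theorem A] in three ways: the base point is arbitrary, the parametrisation is injective, and it reaches every nearby Zoll system. At trivial systems it confirms the expectation of [BP].

The next theorem produces Zoll systems far from the trivial ones.

**Theorem B.** *Let $g$ be any Riemannian metric on $M$. There are $\varepsilon_0\in(0,\infty]$, metrics $g_\varepsilon$ conformal to $g$, and functions $b_\varepsilon$, all smooth in $\varepsilon\in[0,\varepsilon_0)$, such that*
$$g_0=g,\qquad b_0=1,\qquad (g_\varepsilon,b_\varepsilon/\varepsilon)\in\mathcal Z\quad\text{for }0<\varepsilon<\varepsilon_0 .$$
*Different pairs $(g,\varepsilon)$ give different systems. If $g$ has nonpositive curvature, one can take $\varepsilon_0=\infty$.*

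Thus the metrics that carry a Zoll magnetic field are dense in every conformal class. The dependence on $\varepsilon$ is necessary. By [AB2, Theorem 1.9], if $b\not\equiv0$ and $(g,b/\varepsilon)$ is Zoll for a sequence $\varepsilon\to0$, then $b$ and the curvature of $g$ are constant.

We also obtain Guillemin's theorem at an arbitrary Zoll metric.

**Corollary.** *Let $g$ be any Zoll metric on $S^2$, and let $f$ integrate to zero over every closed geodesic. There is a smooth family of Zoll metrics $e^{2\sigma_t}g$ with $\sigma_0=0$ and $\dot\sigma_0=f$.*

These results rest on a global bijection, Theorem C in §2.

**Credit.** The complex structure in §2.1, and the use of discs with Lagrangian boundary in a ruled surface, come from [BP]. The idea of collapsing the orbits to obtain a compact complex surface comes from [LM1]. The twisted cotangent bundle is that of Semmes and Donaldson [D]. The link between Hele-Shaw domains and holomorphic discs is due to Ross and Witt Nyström [RW]. The proofs below do not use any theorem of [BP].

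## 2. The correspondence

### 2.1. The disc bundle

Let $Z$ be the closed unit disc bundle of $g$, with zero section $M$ and boundary $N$. Let $V$ generate the fibre rotations. If $g=e^{2\sigma}|dz|^2$ locally, we use the coordinates $z$ and $\mu=e^\sigma dz(v)$ on $Z$. On $N$,
$$\alpha=\tfrac12e^\sigma(\mu^{-1}dz+\mu\,d\bar z).$$
Each summand is independent of the coordinate. We use this formula to extend $\alpha$ and $\Omega$ to complex forms on $Z\setminus M$. Differentiation gives
$$\Omega=\frac{e^\sigma}{2\mu^2}(d\mu-q\,d\bar z)\wedge(dz-\mu^2d\bar z),\qquad q=\sigma_{\bar z}\mu+i\lambda e^\sigma\mu^2-\sigma_z\mu^3. \tag{1}$$
The kernel of $\Omega$ extends over $M$ as the bundle
$$\mathscr D=\operatorname{span}(\Xi,\partial_{\bar\mu}),\qquad \Xi=\partial_{\bar z}+\mu^2\partial_z+q\,\partial_\mu .$$
We have
$$[\Xi,\partial_{\bar\mu}]=0,\qquad \Xi\equiv e^\sigma\mu F \pmod{\partial_{\bar\mu}}\ \text{ on }N. \tag{2}$$
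On the interior $Z^\circ$, the bundle $\mathscr D$ is the $(0,1)$-bundle of a complex structure. The fibres and the zero section are complex curves, and the zero section carries the complex structure of $g$.

When $g$ varies, we identify the disc bundles by the positive symmetric fibrewise isometries. These are complex linear. Both $\Omega$ and $\mathscr D$ then depend smoothly on $m$.

### 2.2. The ruled surface

Fix an area form $\omega_0$ of total area 1. For $j\in\mathcal J$, let $\rho:\Lambda_j\to M$ be the bundle of $(1,0)$-forms. Its tautological form is $\theta=\eta\,dw$, where $w$ is a holomorphic coordinate on $M$. For $c\in\mathbb C$ put
$$\Upsilon=d\theta+c\,\rho^*\omega_0 .$$
Locally $c\,\omega_0=d(\kappa\,dw)$ for a smooth function $\kappa$. Hence
$$\Upsilon=d\xi\wedge dw,\qquad \xi=\eta+\kappa .$$
The charts $(w,\xi)$ define a holomorphic affine line bundle. Adding the section $Q=\{\xi=\infty\}$ gives a ruled surface $W=W_{j,c}$, on which $\Upsilon$ has divisor $-2Q$.

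Equivalently, $W=\mathbb P(\Lambda_j\oplus\mathbb C)$, where a section $(\gamma,t)$ is holomorphic when $\bar\partial t=0$ and $d\gamma+ct\,\omega_0=0$. Identifying the bundles $\Lambda_j$ by projection, we regard the $W_{j,c}$ as a smooth family of complex structures on one manifold.

**Lemma 1.** *Let $\rho:W'\to(M,j)$ be a holomorphic $\mathbb P^1$-bundle with a holomorphic section $Q'$. Let $\Upsilon'$ be a meromorphic 2-form with divisor $-2Q'$. Then $(W',\Upsilon')$ is isomorphic over $M$ to $(W_{j,c},\Upsilon)$ for a unique $c$. The isomorphism is unique up to translation by a holomorphic 1-form.*

*Proof.* Take a local trivialisation with $Q'=\{y=\infty\}$, and write $\Upsilon'=G\,dy\wedge dw$. The function $G$ has no zeros or poles, so it depends only on $w$. Put $\xi=Gy$. The local forms $\xi\,dw$ differ on overlaps by holomorphic forms from the base.

Choose a smooth section $s$ of $W'\setminus Q'$. The map
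$$(\xi-\xi\circ s\circ\rho)\,dw:\ W'\setminus Q'\to\Lambda_j \tag{3}$$
is globally defined. It is obtained by integrating $\Upsilon'$ along the fibres, starting at $s$. It takes $\Upsilon'$ to $d\theta+\rho^*s^*\Upsilon'$.

Translating $s$ by a $(1,0)$-form $\gamma$ adds $d\gamma$ to $s^*\Upsilon'$. The image of $d:\Omega^{1,0}\to\Omega^2$ consists of the forms of integral zero, and its kernel consists of the holomorphic forms. So we can arrange $s^*\Upsilon'=c\,\omega_0$, with $c=\int s^*\Upsilon'$.

Any isomorphism over $M$ that preserves the 2-form preserves $d\xi$ along the fibres. It is therefore a translation, which gives uniqueness. ∎

For $M=S^2$ and $c\ne0$, the lemma gives the model
$$W=\mathbb P^1\times\mathbb P^1,\qquad \rho(w,w')=w,\qquad Q=\{w=w'\},\qquad \xi=\frac{c}{2\pi i\,(w-w')} . \tag{4}$$
Indeed, $d\xi\wedge dw$ has integral $c$ over the section $w'=-1/\bar w$. The swap $\varsigma(w,w')=(w',w)$ satisfies $\varsigma^*\Upsilon=-\Upsilon$. So passing to the other ruling replaces $c$ by $-c$.

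### 2.3. Discs

Let $c$ be real. Taking imaginary parts identifies $\Lambda_j$ with $T^*M$, and $\operatorname{Im}\Upsilon$ with the canonical symplectic form.

A closed connected embedded surface $P\subset T^*M$ is *admissible* if $\operatorname{Im}\theta|_P$ is exact and $\Upsilon|_P$ vanishes nowhere. Thus $P$ is an exact Lagrangian that is totally real in $W$.

A *disc* is a holomorphic map $u:(D,\partial D)\to(W,P)$, smooth on the closed unit disc $D$, that meets $Q$ only at $\mu=0$ and does so transversally. Its *centre* is $\rho(u(0))$. Near $0$ write
$$w\circ u=w_0+w_1\mu+\cdots,\qquad \xi\circ u=\xi_{-1}\mu^{-1}+\xi_0+\cdots .$$
The nonzero covector $\xi_{-1}dw$ does not depend on the chart. Neither does the *action*
$$a(u)=2\pi i\,\xi_{-1}w_1 .$$
Since $u^*\Upsilon=0$, Stokes' theorem on the punctured disc gives
$$a(u)=\int_{\partial D}u^*\theta+c\int_D(\rho u)^*\omega_0 .$$
Hence the action is real.

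A *disc family* is a smooth choice, up to rotation, of one disc with each centre $x\in M$, all of the same action $a$. It defines the metric
$$g=4|\xi_{-1}\,dw|^2 .$$
In a local coordinate $z=w$, rotate the discs so that $\xi_{-1}<0$. This means $\xi_{-1}=-\frac12e^\sigma$. Since $e^\sigma\mu^{-1}dz$ is coordinate independent, these parametrisations patch to a map $\beta:Z\to W$.

A *twistor datum* consists of $j\in\mathcal J$, a real number $c\neq0$, an admissible surface $P\subset W_{j,c}$, and a disc family. If $M=S^2$, we require $c>0$.

**Theorem C.** *The equation $\beta^*\Upsilon=\Omega$ defines a bijection between twistor data and Zoll magnetic systems on $M$. The map $\beta$ is a biholomorphism $Z^\circ\to W\setminus P$, and $\beta|_N:N\to P$ is the orbit fibration.*

## 3. From discs to Zoll systems

**Proposition 2.** *For every twistor datum, $\beta^*\Upsilon$ is the form $\Omega$ of a Zoll system $(g,\lambda)$.*

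*Conversely, let $m$ be a magnetic system. Suppose that a smooth map $\beta:Z\to W$ restricts over each $x$ to a disc with centre $x$, and that $\beta^*\Upsilon=\Omega$. Then the action is constant and $\xi_{-1}=-\frac12e^\sigma$.*

*Proof.* In both cases $\beta^*\Upsilon$ is closed and is annihilated by $\partial_{\bar\mu}$. Its coefficients are therefore holomorphic in $\mu\ne0$, and
$$\beta^*\Upsilon=\sum_k\mu^k\Big(\frac{d\mu}{i\mu}\wedge A_k+B_k\Big),$$
where $A_k$ and $B_k$ are local forms on $M$. Near $\mu=0$ this is the differential of
$$\beta^*(\xi\,dw)=\xi_{-1}\mu^{-1}dz+\Big(\frac a{2\pi}\frac{d\mu}{i\mu}+\xi_0\,dz+\xi_{-1}dw_1\Big)+(\text{terms with }k\ge1).$$
So there are no terms with $k<-1$, the term with $k=-1$ is $d(\xi_{-1}\mu^{-1}dz)$, and $A_0=-da/2\pi$. Comparison with $\Omega$ proves the converse statement.

For a twistor datum, $A_0=0$ and $\xi_{-1}=-\frac12e^\sigma$. Since $\Upsilon|_P$ is real, $A_{-k}=\bar A_k$ and $B_{-k}=\bar B_k$. Hence $\beta^*\Upsilon=\pi^*B_0-d\alpha$ with $B_0$ real. This is the form $\Omega$ of a magnetic system.

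On $N$ the form $\Omega$ has rank two. Therefore $\beta|_N:N\to P$ is a submersion with kernel $\mathbb RF$. By compactness it is a fibre bundle. So all orbits are closed and their minimal period is smooth, which means that the system is Zoll. ∎

By (1), the identity $\beta^*\Upsilon=\Omega$ has two further consequences. The discs are immersed up to the boundary. Also, $\beta^*$ maps the $(1,0)$-forms isomorphically onto the annihilator $\mathscr D^\perp$, including along $N$.

**Lemma 3.** *An immersed disc $u$ has surjective linearised Cauchy–Riemann operator, and the constraint $u(0)\in Q$ is transverse. The nearby discs form a 4-manifold, on which the centre, $\arg\xi_{-1}$ and $a$ are local coordinates.*

*Proof.* The form $\mu^2\Upsilon$ is holomorphic and nondegenerate along $u$. So $\zeta\mapsto s_\zeta=\mu\,\Upsilon(\zeta,i\mu u')$ gives an exact sequence
$$0\to TD\to u^*TW\to\mathbb C\to0$$
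of holomorphic bundles. The boundary conditions on the outer terms are $i\mu\mathbb R$ and $\mu\mathbb R$. Both have Maslov index two, so $\bar\partial$ is onto for both [MS, Theorem C.1.10]. Their holomorphic sections are $e+r\mu+\bar e\mu^2$ with $e\in\mathbb C$ and $r\in\mathbb R$, multiplied by $i$ in the first case.

It follows that $\bar\partial$ is onto for $u^*TW$. Its kernel has dimension six and evaluates onto $T_{u(0)}W$. The discs near $u$ therefore form a 4-manifold.

Let $\zeta$ be a tangent vector to this manifold that fixes the centre. Then
$$\Upsilon(\zeta,i\mu u')=i\mu(\dot\xi w'-\dot w\xi')$$
is holomorphic on $D$ and real on $\partial D$, so it is constant. Its value at $0$ is $i(\dot\xi_{-1}w_1+\xi_{-1}\dot w_1)=\dot a/2\pi$. If $\dot a=0$, then $\zeta$ comes from an infinitesimal automorphism of $D$ fixing $0$, that is, from a rotation. A nonzero rotation changes $\arg\xi_{-1}$. ∎

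This lemma does not use compactness of $M$ or $P$. With the implicit function theorem for holomorphic discs [MS], it gives the following statement.

**Persistence.** *Take a compact family of immersed discs of action $a$, and perturb $(j,c,P,a)$, keeping $P$ admissible. Near each disc there is a disc with the same centre and the new action, unique up to rotation. It depends smoothly on all parameters.*

One neighbourhood of the parameters suffices for all orders of differentiability. Indeed, the perturbed discs are smooth by elliptic regularity and remain immersed. So Lemma 3 and the implicit function theorem apply at each of them, in every Sobolev norm.

## 4. From Zoll systems to discs

Throughout this section, $m$ is an arbitrary Zoll system.

### 4.1. The orbit surface

Let $SP=(TP\setminus0)/\mathbb R_+$.

**Lemma 4.** *The surface $P$ has the genus of $M$, and the map*
$$\nu:N\to SP,\qquad \nu(n)=[dp(V_n)],$$
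*is a diffeomorphism. The orbit class in $H_1(N;\mathbb R)$ is a multiple of the class of a fibre of $\pi$.*

*Proof.* For a closed 1-form $\delta$ on $N$, compute $\int_N\delta\wedge\Omega$ using each of the two fibrations. This gives
$$\Big(\int_{\rm orbit}\delta\Big)\int_P\omega_P=\pm\Big(\int_{\rm fibre}\delta\Big)\int_MB,$$
which proves the last assertion.

An oriented circle bundle of Euler number $e$ over a surface of genus $h$ has $H_1=\mathbb Z^{2h}\oplus\mathbb Z/e\mathbb Z$. This group determines $h$ and $|e|$. So $P$ has the genus of $M$, and $p$ has Euler number $\pm\chi(M)$.

Let $\psi_t$ be the flow, and put $y(t)=dp(V_{\psi_tn})\in T_{p(n)}P$. Then
$$\omega_P(y,\dot y)=\Omega(V,[F,V])=1. \tag{5}$$
Hence $\nu$ is a fibrewise covering, of some degree $k\ge1$. Comparing Euler numbers gives $|\chi(P)|=k|\chi(M)|$. So $k=1$ unless $M$ is a torus.

On the torus we use the theorem of Giroux and Kanda [Gi, K]: the contact structures
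$$\mathcal C_k=\ker(\sin k\vartheta\,dx_1-\cos k\vartheta\,dx_2),\qquad k\ge1,$$
on $T^3$ are pairwise non-diffeomorphic.

The plane field $\operatorname{span}(F,V)$ is the canonical contact structure of $N=SM$. It is also the pullback under $\nu$ of the canonical contact structure of $SP$. The orbit class and the fibre class of $\pi$ are primitive and proportional in $\pi_1(N)=\mathbb Z^3$, so they agree up to sign.

The subgroup $\nu_*\pi_1(N)\subset\pi_1(SP)=\mathbb Z^3$ has index $k$, so it contains $k\mathbb Z^3$. Let $\hat N$ be the cover of $SP$ belonging to $k\mathbb Z^3$. Its contact structure is $\mathcal C_k$.

The space $\hat N$ also covers $N$. Its fundamental group contains the orbit class, and hence the fibre class of $\pi$. So $\hat N=S\hat M$ for a torus $\hat M$ covering $M$, and its contact structure is $\mathcal C_1$. Therefore $k=1$. ∎

By (5) and Lemma 4, $y$ makes exactly one turn in each period. Consequently:

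> **(T)** The minimal period $T(n)$ is the second positive zero of $t\mapsto\Omega(d\psi_tV_n,V_{\psi_tn})$. All zeros of this function are simple.

### 4.2. Collapsing the orbits

Call an object *flat* if it vanishes to infinite order along $N$. Call a map $\varphi$ from a collar of $N$ to a complex manifold $Y$ *almost holomorphic* if its fibrewise $\bar\partial$ is flat.

In collar coordinates $e^{-r}n$, the fibrewise Cauchy–Riemann equation is $\partial_r\varphi=J\,V\varphi$. It determines all $r$-derivatives at $r=0$ recursively from $\varphi|_N$. By Borel's lemma, every smooth map $N\to Y$ has an almost holomorphic extension. The Taylor series of the extension depends locally and continuously on the boundary values. In particular, an almost holomorphic function that vanishes on $N$ is flat.

We also use the fact that bounded holomorphic functions extend across real submanifolds of codimension two. This holds because such a submanifold has cut-off functions whose gradients tend to zero in $L^1$.

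**Lemma 5.** *Embed $P$ as a totally real surface in a complex surface $Y$, and let $\varphi$ be an almost holomorphic extension of $p$.*

1. *The map $\varphi$ lifts to a diffeomorphism from a collar of $N$ onto a boundary collar of the oriented real blow-up $[Y,P]$.*
2. *The structure $\varphi_*\mathscr D$ extends to a smooth integrable complex structure near $P$, for which $P$ is totally real.*
3. *The form $\varphi_*\Omega$ extends to a nowhere vanishing holomorphic form near $P$, and restricts to $\omega_P$ on $P$.*

*Proof.* In a tubular neighbourhood, the normal component of $\varphi$ is $r\,h(n,r)$, where $h(n,0)$ is the normal part of $J\,dp(V_n)$. This is nonzero. The lift has radial coordinate $r|h|$ and direction $h/|h|$, so it is smooth. On $N$ it equals $\nu$, once $J$ is used to identify $TP$ with the normal bundle. Lemma 4 now gives part 1.

Let $y^1,y^2$ be holomorphic coordinates on $Y$. By (2), the function $\Xi(y^l\circ\varphi)$ is almost holomorphic and vanishes on $N$. It is therefore flat.

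So $\varphi^*dy^l$ differs by a flat form from its orthogonal projection to $\mathscr D^\perp$. A flat form on $[Y,P]$ descends to a smooth form on $Y$ that vanishes to infinite order on $P$. The reason is that derivatives of polar coordinates grow only like powers of $1/r$. For the same reason, this descent is continuous in the $C^\infty$ topology.

Thus the $(1,0)$-forms of $\varphi_*\mathscr D$ have a smooth frame $e^1,e^2$ that agrees with $dy^1,dy^2$ to infinite order on $P$. The extended structure is integrable by continuity, and the Newlander–Nirenberg theorem gives part 2.

Finally, (1) shows that $\Omega=G\,\varphi^*(e^1\wedge e^2)$, with $G$ smooth and nonzero up to $N$. So the holomorphic form $\varphi_*\Omega$ is bounded above and below near $P$, and it extends without zeros. Its restriction to $P$ is $\omega_P$ by continuity. ∎

### 4.3. Proof of Theorem C

**Existence.** Apply Lemma 5 to any totally real embedding of $P$, for example the diagonal in $P\times\bar P$. Glue the resulting neighbourhood of $P$ to $Z^\circ$. We obtain a compact complex surface $W'$ and a smooth map $\beta':Z\to W'$ that collapses the orbits. By (1), $\Omega$ descends to a meromorphic form $\Upsilon'$ with divisor $-2Q'$, where $Q'$ is the zero section.

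Lemma 4 gives $\chi(W')=\chi(M)+\chi(P)=2\chi(M)$. The group $H_1(W';\mathbb R)$ is the quotient of $H_1(Z;\mathbb R)$ by the orbit class, and this class is zero there by Lemma 4. So $b_1(W')=b_1(M)$.

All plurigenera of $W'$ vanish. Indeed, a pluricanonical form divided by the corresponding power of $\Upsilon'$ is a holomorphic function that vanishes on $Q'$.

By the Enriques–Kodaira classification [BHPV, Chapter VI], a surface with even $b_1$ and vanishing plurigenera is either $\mathbb P^2$ or an iterated blow-up of a $\mathbb P^1$-bundle over a curve of genus $b_1/2$. The Euler characteristic shows that $W'$ is itself such a bundle. For a fibre $C$, adjunction gives
$$-2=K_{W'}\cdot C=-2\,Q'\cdot C .$$
So $Q'$ is a section, and it identifies the base with $(M,j)$.

Lemma 1 now identifies $(W',\Upsilon')$ with some $(W_{j,c},\Upsilon)$. We have
$$0\ne\int_P\omega_P=c\,\deg(\rho|_P).$$
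Hence $c$ is real and nonzero, and $\deg(\rho|_P)\ne0$. On the sphere we choose the ruling with $c>0$.

A map of nonzero degree is injective on real cohomology. Since the genera agree,
$$\rho^*:H^1(M;\mathbb R)\to H^1(P;\mathbb R)\quad\text{is an isomorphism.} \tag{6}$$
The form $\operatorname{Im}\theta|_P$ is closed. By (6), a unique translation by a holomorphic 1-form makes it exact. Proposition 2 shows that we have a twistor datum inducing $m$.

**Uniqueness.** Let $\beta:Z\to W$ come from any datum inducing $m$. It is constant on orbits, so $\beta=\Phi\circ\beta'$ for a continuous map $\Phi:W'\to W$. This map is holomorphic off the collapsed surface, and hence everywhere.

Since $\Phi^*\Upsilon=\Upsilon'$, it is a local biholomorphism off $Q'$. It is one along $Q'$ too, because the discs are transverse to $Q$. Each point of $Q$ has exactly one preimage. So $\Phi$ is a biholomorphism. This proves the last sentence of Theorem C, and shows that $\beta$ lifts to a diffeomorphism $Z\to[W,P]$.

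Two data inducing $m$ therefore differ by a biholomorphism that preserves $\Upsilon$ and is the identity on $Q\cong M$. In positive genus it preserves the ruling, since every rational curve is a fibre. On the sphere it preserves the ruling because both values of $c$ are positive; see (4).

By Lemma 1, the values of $c$ agree and the map is translation by a holomorphic 1-form. This form is zero by exactness and (6). ∎

## 5. Charts: proof of Theorem A(1)

Let $m$ have datum $(j_0,c_0,P,\beta)$, with action $a_0$. By Weinstein's neighbourhood theorem, the exact Lagrangians near $P$ are the graphs $P_h$ of $dh$, for small $h\in C^\infty(P)/\mathbb R$. We choose the sign so that the normal variation $\zeta$ in the direction $\dot h$ satisfies
$$\operatorname{Im}\Upsilon(\zeta,\cdot)|_{TP}=d\dot h .$$

Persistence gives a disc family for every $(j,h,c,a)$ in a neighbourhood $\mathcal U$ of $\tau_0=(j_0,0,c_0,a_0)$. Let $\Psi(j,h,c,a)$ be its Zoll system. The map $\Psi$ is smooth, and it is injective by Theorem C. It remains to show that it is open.

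**Proposition 6.** *If $m_i\to m$ in $\mathcal Z$, then the twistor data converge. That is, $(j_i,c_i,a_i)\to(j,c,a)$, $P_i\to P$ and $\beta_i\to\beta$.*

*Proof.* We repeat the construction of §4 with convergent choices.

*Step 1: the orbit fibrations.* By (T) and the implicit function theorem, the period functions converge: $T_i\to T$ in $C^\infty$. So the circle actions converge.

Embed $P$ in a Euclidean space. Average $p$ over the $i$-th circle action, and project back to $P$. This gives invariant maps $p_i:N\to P$ with $p_i\to p$. For large $i$ they are submersions with connected fibres. So they are orbit fibrations for $m_i$.

*Step 2: the complex surfaces.* The Taylor series of the almost holomorphic extensions of $p_i$ into $W$ converge to the Taylor series of $\beta$. The map taking a section of $\beta^*TW$ to its Taylor series along $N$ is a continuous linear surjection of Fréchet spaces, so it is open. We can therefore choose extensions
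$$\varphi_i=\exp_\beta\zeta_i:Z\to W,\qquad \zeta_i\to0,$$
with $\zeta_i$ supported in a fixed collar.

Their lifts to $[W,P]$ converge to the lift of $\beta$, so they are diffeomorphisms for large $i$. Lemma 5 gives complex structures $J_i$ and meromorphic forms $\Upsilon_i$ on $W$.

The proof of that lemma shows that $J_i\to J$ in $C^\infty$, and that $\Upsilon_i\to\Upsilon$ locally uniformly on $W\setminus Q$. Since $\Upsilon_i$ is $J_i$-holomorphic, elliptic estimates improve this to local $C^\infty$ convergence.

*Step 3: the rulings.* The fibres of $\rho$ are spheres with trivial normal bundle. By the implicit function theorem, each deforms uniquely to a $J_i$-holomorphic sphere through the same point of $Q$. These spheres are the fibres of maps $\rho_i\to\rho$.

By §4.3, $(W,J_i)$ is ruled over $(M,j_i)$. In positive genus every holomorphic sphere is a fibre. In genus zero the surface is $\mathbb P^1\times\mathbb P^1$, and every holomorphic sphere of square zero is a fibre of one of the two rulings. Hence $\rho_i$ is a holomorphic ruling.

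*Step 4: normalisation.* Let $s$ be the zero section of $\Lambda_j$. Apply (3) with the sections $s_i=s\circ(\rho_is)^{-1}$. Then $s_i^*\Upsilon_i\to c\,\omega_0$, so $c_i\to c$.

The correcting $(1,0)$-forms in Lemma 1 can be chosen to tend to zero, by using the Green operator on $M$. By (6), the holomorphic forms needed to restore exactness also tend to zero.

We obtain isomorphisms $\Phi_i:(W,J_i)\to W_{j_i,c_i}$ with $\rho\Phi_i=\rho_i$. They converge to the identity on compact subsets of $W\setminus Q$. The datum of $m_i$ has $P_i=\Phi_i(P)$ and $\beta_i=\Phi_i\varphi_i$.

Thus $P_i\to P$ and $\rho\beta_i\to\rho\beta$, and $\beta_i\to\beta$ away from the zero section. Near the zero section, $\mu\cdot(\xi\circ\beta_i)$ is holomorphic in $\mu$. Cauchy's formula gives convergence there, and also $a_i\to a$. ∎

Now suppose that $m_i\in\mathcal Z$ and $m_i\to\Psi(\tau)$. By Proposition 6, the parameters $\tau_i$ of $m_i$ tend to $\tau$. By the uniqueness in Persistence, $m_i=\Psi(\tau_i)$ for large $i$.

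Since the spaces are metrisable, $\Psi$ has open image and continuous inverse. The transition maps between these charts are changes of Weinstein chart, so they are smooth. ∎

**Relation to [BP].** By Lemma 1, the model surfaces of [BP] are among the $W_{j,c}$. Their condition that the tangent lines of the discs along $Q$ form a holomorphic bundle says that the slope $\xi_{-1}w_1$ is constant. So their construction, restricted to exact forms, is $\Psi$ at a trivial system with $j$ and $c$ fixed.

Fixing $c$ only fixes the scale. Indeed,
$$(g,B)\mapsto(s^2g,sB)\quad\text{corresponds to}\quad(c,P,a)\mapsto(sc,sP,sa), \tag{7}$$
and this multiplies $\Omega$ by $s$. Their moduli space ignores the scale. Hence the image of their map contains a full neighbourhood of the trivial system, as they expected.

## 6. Infinitesimal deformations

**Lemma 7.** *Let $v\in C^\infty(N,\mathbb C)$, and suppose that $Fv$ has no fibrewise Fourier modes of degree less than $-1$. Then there are an extension $\tilde v$ to $Z$ and a closed complex 1-form $\delta$ on $W$ such that*
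$$(d\tilde v+\beta^*\delta)(\partial_{\bar\mu})=0$$
*and $\operatorname{Im}\delta|_P$ is exact.*

*Proof.* Let $\tilde v$ be almost holomorphic. Let $H$ be the fibrewise holomorphic extension of $e^\sigma\mu\,Fv$. The form $H\,d\bar z$ is globally defined. Its differential vanishes on $\mathscr D\times\mathscr D$, so its $(0,1)$-part is $\bar\partial$-closed.

The function $H-\Xi\tilde v$ is almost holomorphic and vanishes on $N$. Thus $(H\,d\bar z-d\tilde v)|_{\mathscr D}$ is flat. As in Lemma 5, it descends to a smooth $\bar\partial$-closed $(0,1)$-form on $W$.

Since $W$ is Kähler, Hodge theory shows that this form is the $(0,1)$-part of a closed form $\delta$. Then $d\tilde v+\beta^*\delta$ agrees with $H\,d\bar z$ on $\mathscr D$, so it annihilates $\partial_{\bar\mu}$.

Adding the pullback of a holomorphic 1-form on $M$ preserves this property. By (6), such an addition makes $\operatorname{Im}\delta|_P$ exact. ∎

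### Proof of Theorem A(2)

**The image lies in $T_m$.** Along a curve in the chart, $\Omega_s=p_s^*\omega_s$ with $p_s$ and $\omega_s$ smooth in $s$. Hence $\dot\Omega=d\gamma+p^*\dot\omega$, where $\gamma=\omega_P(\dot p,dp\,\cdot)$ annihilates $F$. So $p_*\dot\Omega=0$.

For a curve with $j$ fixed, put $\zeta=\dot\beta$ and $\Gamma=\Upsilon(\zeta,d\beta\,\cdot)$. Differentiating $\beta^*\Upsilon=\Omega$ gives
$$\dot\Omega=d\Gamma+\dot c\,(\rho\beta)^*\omega_0\qquad\text{on }Z\setminus M. \tag{8}$$

**Injectivity.** Suppose $\dot m=0$. Then $\dot j=0$. On $N$, both $\Gamma$ and $d\Gamma$ annihilate $F$, so $\Gamma|_N$ descends to $P$. Integrating (8) over $P$ gives $\dot c=0$.

Now $\Gamma$ is a closed $(1,0)$-form on $W\setminus(P\cup Q)$. So $\zeta$ is a holomorphic vector field there. It is bounded and vanishes on $Q$, so it extends holomorphically to $W$.

The projection $d\rho(\zeta)$ is constant on each fibre, and hence zero. It follows that the closed form $\Gamma$ is the pullback of a holomorphic 1-form on $M$. Its imaginary part on $P$ is $d\dot h$, so it vanishes by (6). Therefore $\zeta=0$, which gives $\dot h=0$ and $\dot a=0$.

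**Surjectivity.** Let $\dot m\in T_m$. After subtracting $d\Psi(\dot j,0,0,0)$, we may assume that $\dot g=2\dot\sigma g$.

Average $\dot\Omega$ over the circle action of the flow. By Cartan's formula, this changes $\dot\Omega$ by the differential of a form that annihilates $F$. Since $p_*\dot\Omega=0$, the average descends to $P$. There it is a constant multiple of $\omega_P$ plus an exact form. After subtracting a multiple of the scaling variation (7), we have
$$\dot\Omega=d\gamma,\qquad \gamma\text{ real},\qquad\gamma(F)=0 .$$

The form $\gamma+\dot\sigma\alpha$ has differential $\pi^*\dot B$. So it differs by an exact form from its average $\gamma_0$ over fibre rotations, and $\ell=\gamma_0(V)$ is constant. Thus
$$\gamma=-\dot\sigma\alpha+\gamma_0+dv,\qquad \gamma_0=\ell\,\frac{d\mu}{i\mu}+(\text{a local form on }M).$$
The function $Fv=\dot\sigma-\gamma_0(F)$ has only the modes $-1,0,1$. Apply Lemma 7, write $\operatorname{Im}\delta|_P=d\dot h$, and define
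$$\Gamma=-\dot\sigma\alpha+\gamma_0+d\tilde v+\beta^*\delta\qquad\text{on }Z\setminus M .$$

This form annihilates $\partial_{\bar\mu}$. Its coefficients are holomorphic in $\mu\ne0$, and
$$\Gamma_z=-\tfrac12\dot\sigma e^\sigma\mu^{-1}+O(1),\qquad\Gamma_\mu=-i\ell\mu^{-1}+O(1). \tag{9}$$
The function $\Gamma(\Xi)$ vanishes on $N$ by (2), and so it vanishes everywhere. Thus $\Gamma$ is a section of $\mathscr D^\perp$. Hence $\Gamma=\Upsilon(\zeta,d\beta\,\cdot)$ for a unique section $\zeta$ of $\beta^*TW$ over $Z\setminus M$.

Write $\zeta=(\dot w,\dot\xi)$, so that $\Gamma=\dot\xi\,dw-\dot w\,d\xi$. By (1) and Cramer's rule,
$$\dot w=2e^{-\sigma}\mu^2(w_\mu\Gamma_z-w_z\Gamma_\mu),\qquad \dot\xi=2e^{-\sigma}\mu^2(\xi_\mu\Gamma_z-\xi_z\Gamma_\mu).$$
So $\zeta$ is fibrewise holomorphic, with $\dot w=O(\mu)$ and $\dot\xi=O(\mu^{-1})$. In the coordinates $(w,1/\xi)$, it extends by zero over $\mu=0$. Comparing residues in (9) gives
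$$\dot\xi_{-1}=-\tfrac12\dot\sigma e^\sigma,\qquad \dot a=2\pi i(\dot\xi_{-1}w_1+\xi_{-1}\dot w_1)=2\pi\ell .$$
On $N$ we have $\operatorname{Im}\Gamma=p^*d\dot h$.

Thus, on each disc, $\zeta$ solves the linearised boundary problem for the variation $\dot h$ of $P$. It fixes the centre and $\arg\xi_{-1}$, and it changes the action by $2\pi\ell$. By Lemma 3 these conditions determine $\zeta$. So $\zeta$ is the derivative of $\beta$ in the direction $(0,\dot h,0,2\pi\ell)$.

The formula for $\dot\xi_{-1}$ shows that the metric varies by $2\dot\sigma g$ in this direction. By (8), the form $\Omega$ varies by $d\Gamma|_N=d\gamma=\dot\Omega$. Hence $d\Psi(0,\dot h,0,2\pi\ell)=\dot m$. ∎

### Proof of the Corollary

Use the model (4). If $u$ is a disc of action $a$, then $\mu\mapsto\varsigma u(-\mu)$ has the same centre, the same $\xi_{-1}$, and action $c-a$. This operation changes $\Omega$ into $-\pi^*B-d\alpha$. So the involution $(g,\lambda)\mapsto(g,-\lambda)$ acts on data by
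$$(P,a)\mapsto(\varsigma P,c-a).$$
By Theorem C, the datum of $(g,0)$ has $\varsigma P=P$ and $a=c/2$.

The variation $(2fg,0)$ has $\dot\Omega=-d(f\alpha)$, so it lies in $T_{(g,0)}$. Write it as $d\Psi(0,\dot h,\dot c,\dot a)$. Subtracting a scaling variation, which we restore at the end, we may assume $\dot c=0$.

The variation is fixed by the involution. Since $d\Psi$ is injective, $\dot a=0$ and the normal variation of $P$ is $\varsigma$-invariant.

Extend this normal variation to a compactly supported Hamiltonian vector field on $T^*M$. Its average under $\varsigma$ is again Hamiltonian and induces the same normal variation. The flow of the average gives $\varsigma$-invariant admissible surfaces $P_t$.

The systems with parameters $(P_t,c,c/2)$ are fixed by the involution. So they have $\lambda=0$, and they have the required derivative. ∎

## 7. Proof of Theorem B

Let $g$ have complex structure $j$ and area form $\omega$. Put $c=\int\omega$, and write $\omega=c\,\omega_0+d(i\partial h_0)$ with $h_0$ real. Translation by $i\partial h_0$ preserves exactness. So we may work with
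$$\Upsilon=d\theta+\rho^*\omega,\qquad P=\text{the zero section}.$$
This surface is admissible, since $\Upsilon|_P=\omega$.

Let $u$ be a disc and put $f=\rho u$. For $H$ holomorphic near $D$, Stokes' theorem applied to $H\,u^*\theta$ gives
$$\int_DH\,f^*\omega=a(u)\,H(0). \tag{10}$$
So $f$ parametrises a mean value, or Hele-Shaw, domain of area $a(u)$, as in [RW].

### 7.1. Small discs

For each unit vector $n\in N$, choose a holomorphic coordinate $w_n$ centred at $\pi(n)$, with $dw_n(n)=1$. The constant curvature metric in the conformal class provides such coordinates on a fixed disc $|w_n|\le r_0$. They are smooth in $n$ and satisfy $w_{e^{it}n}=e^{-it}w_n$.

On this disc solve $\frac i2\partial\bar\partial\phi=\omega$ with zero boundary values. Subtract the harmonic part of the quadratic Taylor polynomial. We obtain potentials
$$\phi_n=|w_n|^2+O(|w_n|^3),$$
which are smooth in $n$ and, as functions on $M$, depend only on $\pi(n)$. With $\kappa=-\frac i2\partial_w\phi_n$, the surface $P$ is $\{\xi=\kappa\}$.

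Rescale by $(w,\xi)=\varepsilon(\hat w,\hat\xi)$. Over $|\hat w|<2$, the surface becomes
$$\hat\xi=-\tfrac i2\,\partial_{\hat w}\big(\varepsilon^{-2}\phi_n(\varepsilon\hat w)\big).$$
This family is smooth up to $\varepsilon=0$, where it is $\hat\xi=-\frac i2\overline{\hat w}$. The limiting surface bounds the immersed disc
$$(\hat w,\hat\xi)=\Big(i\mu,-\frac1{2\mu}\Big),$$
which has centre $0$ and action $\pi$.

Persistence gives unique nearby discs $u_{n,\varepsilon}$ with centre $0$, action $\pi$ and $\hat\xi_{-1}<0$. They are smooth in $(n,\varepsilon)$. By uniqueness, $u_{e^{it}n,\varepsilon}(\mu)=u_{n,\varepsilon}(e^{it}\mu)$ as maps into $W$. For small $\varepsilon>0$ they therefore form a disc family, of action $\pi\varepsilon^2$ in the original coordinates.

By Proposition 2 this family defines a Zoll system. Its metric is $\varepsilon^2g_\varepsilon$, where
$$g_\varepsilon=4|\hat\xi_{-1}|^2g$$
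is smooth in $\varepsilon$ and $g_0=g$.

Its form $\Omega$ is $p_\varepsilon^*\omega$, where $p_\varepsilon(n)=\rho\,u_{n,\varepsilon}(1)$. These maps are smooth in $\varepsilon$, and $p_0=\pi$. The pullback of the magnetic form $B_\varepsilon$ is the rotation average of $\Omega$. So $B_\varepsilon$ is smooth in $\varepsilon$, and $B_0=\omega$.

Now rescale by (7) with $s=1/\varepsilon$. The system $(g_\varepsilon,b_\varepsilon/\varepsilon)$ with $b_\varepsilon=B_\varepsilon/dA_{g_\varepsilon}$ is Zoll, and $b_0=1$.

Its twistor datum has action $\pi\varepsilon$, and its admissible surface is a section on which $\Upsilon=\omega/\varepsilon$. By Theorem C the system determines $j$, $\varepsilon$ and $\omega$. Hence it determines $(g,\varepsilon)$.

### 7.2. Nonpositive curvature

Assume that $g$ has nonpositive curvature, so that $M$ has positive genus. Let $\mathcal N$ be the space of discs, modulo rotation, for which $f=\rho u$ is an immersion. By Lemma 3 and (10),
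$$(\text{centre},a):\mathcal N\to M\times(0,\infty) \tag{11}$$
is a local diffeomorphism. We show that it is proper.

**A boundary estimate.** Every disc with $a>0$ has $f'\ne0$ on $\partial D$. The argument is the biharmonic one of [HJS, HS].

Write $f^*\omega=\frac a\pi\,\varrho\,dA$, with $dA$ the Euclidean area form. Locally $\varrho$ is a constant multiple of $|f'|^2e^{2\sigma\circ f}$. It is subharmonic because the curvature is nonpositive. By (10), $\varrho-1$ is orthogonal to all harmonic functions.

Let $\Delta U=\varrho-1$ with $U|_{\partial D}=0$. Green's formula shows that the normal derivative of $U$ also vanishes on $\partial D$. Moreover $\Delta^2U=\Delta\varrho\ge0$.

By Boggio's theorem, the Green function of $\Delta^2$ on the disc with these boundary conditions is positive [GGS]. So $U\ge0$. On $\partial D$ we obtain $\varrho-1=\partial_r^2U\ge0$, which proves the estimate.

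**Compactness.** Let $u_i\in\mathcal N$ have actions tending to $a\in(0,\infty)$. Let $s$ be the zero section. Gluing $u_i$ to $s\circ f_i$ gives a sphere with intersection number one with $Q$. Since $\pi_2(W)$ is generated by a fibre $C$, this sphere is homotopic to $C$. For a Kähler form $\varpi$ on $W$,
$$\int_Du_i^*\varpi=\int_C\varpi+\int_Df_i^*s^*\varpi\le \text{const}\cdot(1+a(u_i)).$$

We use Gromov compactness in the form proved in [FZ]. A sequence of holomorphic discs of bounded area in a compact manifold, with boundary on a compact totally real submanifold, has a subsequence that converges to a stable map of genus zero with connected boundary.

Every nonconstant sphere in the limit covers a fibre, so it meets $Q$ positively. Every nonconstant disc component also meets $Q$ positively. Indeed, if it missed $Q$, Stokes' theorem would give $\int f^*\omega=0$. Its projection would be constant, so its boundary and then the component itself would be constant.

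The total intersection number with $Q$ is one. So there is exactly one nonconstant component. The integral of $\rho^*\omega$ over it is $a>0$, so it is a disc. Stability excludes any further components.

Thus the $u_i$ converge smoothly after reparametrisation. The limit meets $Q$ once, transversally, at an interior point, which we place at $0$. By the boundary estimate, its projection has no critical point on $\partial D$. By Hurwitz's theorem it has none inside. So the limit lies in $\mathcal N$.

**Conclusion.** The map (11) is a proper local diffeomorphism, and hence a covering. Section 7.1 gives a section over $M\times(0,a_0)$ for some $a_0>0$. By homotopy lifting, it extends to $M\times(0,\infty)$.

We obtain a disc family of action $\pi\varepsilon^2$ for every $\varepsilon>0$, depending smoothly on $\varepsilon$. Proposition 2 and the rescaling in §7.1 complete the proof. ∎
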